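\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\mc}{\mathcal}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator*{\avg}{avg}
\allowdisplaybreaks

\title{Optimal mixing of product replacement on arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

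\begin{document}
\maketitle

\begin{abstract}
We study the product replacement chain on the generating $n$-tuples of a finite group $G$, where $G$ may grow with $n$.
\begin{itemize}
\item For every finite group $G$ and every $n\ge C\log|G|$, the chain mixes in $O(n\log(n|G|))$ steps, with absolute constants. The best general bound known to us was $O(n^2\log|G|)$, which follows from property (T) for $\mathrm{Aut}(F_n)$ as proved by Kaluba, Kielak, and Nowak [Ann.\ of Math., 2021]. In this range we also improve the bound of Pillai and Smith [arXiv, 2026] for $G=\mathbb{F}_2^k$.
\item Cyclic groups attain our bound. This determines, up to a constant factor, the worst mixing time among groups of any given order. For each individual group the bound is within a factor $O(\log n)$ of the truth.
\item With $n=\Theta(\log|G|)$, product replacement generates nearly uniform elements of $G$ in $O(\log^2|G|)$ group operations. The heuristic used in practice therefore matches the purpose-built algorithm of Dixon [Electron.\ J.\ Combin., 2008].
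\end{itemize}
The proof uses an entropy recursion that resembles the recursion for marginals that Jain, Pillai, Sah, Sawhney, and Smith used to study a discrete Kac walk.
\end{abstract}

\section{Introduction}\label{sec:intro}
This paper determines how long the product replacement algorithm must be run, in the worst case, as a function of the order of the group and the length of the tuple, once the tuple has at least logarithmic length.

\subsection{Random generation and product replacement}
Many algorithms of computational group theory need random elements of a finite group $G$ that is given only by generators. Babai \cite{Bab91} showed that $O(\log^5|G|)$ group operations suffice, starting from $O(\log|G|)$ generators. Dixon \cite{Dix08}, developing a proposal of Cooperman \cite{Coo02}, reduced this to
\begin{equation}\label{eq:dixon}
O(\log^2|G|).
\end{equation}
In practice one uses variants of a simpler procedure, due to Celler, Leedham-Green, Murray, Niemeyer, and O'Brien \cite{CLMNO95}. We take it in the form studied in \cite{DS98,PTZ20}.

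\begin{definition}
Let $\Gamma\subseteq G^n$ be the set of $n$-tuples that generate $G$. A step of the \emph{product replacement chain} $(X_t)_{t\ge0}$ on $\Gamma$ picks a uniformly random ordered pair $(i,j)$ of distinct indices and a uniformly random sign $s\in\{\pm1\}$, and replaces the entry $x_i$ by $x_ix_j^{s}$. We call $i$ the \emph{target} and $j$ the \emph{source} of the move. In the \emph{two-sided} chain, an additional fair coin decides between $x_ix_j^s$ and $x_j^sx_i$.
\end{definition}

The uniform measure $\pi$ on $\Gamma$ is stationary. Let $\tmix(\epsilon)$ be the least $t$ such that the law of $X_t$ is within $\epsilon$ of $\pi$ in total variation for every starting tuple, and put $\tmix=\tmix(1/4)$. Estimating $\tmix$ has been the basic theoretical question about the algorithm since its introduction; see the survey \cite{Pak01}.

\subsection{Bounds on the mixing time}
For a \emph{fixed} group and $n\to\infty$, Diaconis and Saloff-Coste \cite{DS96,DS98} proved a bound of order $n^2\log n$ and conjectured the order $n\log n$. Peres, Tanaka, and Zhai \cite{PTZ20}, extending work of Ben-Hamou and Peres \cite{BP18}, proved the conjecture and showed that $\tmix\sim\frac32n\log n$.

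In applications $|G|$ is far larger than $n$, and the dependence on $G$ is what matters. Pak \cite{Pak00} obtained the first polynomial bound for all groups, roughly $\log^9|G|$ when $n$ is of order $\log|G|\log\log|G|$. Lubotzky and Pak \cite{LP01} showed that property (T) for $\mathrm{Aut}(F_n)$ would give a spectral gap independent of $G$. Property (T) was proved by Kaluba, Nowak, and Ozawa \cite{KNO19} for $n=5$, and by Kaluba, Kielak, and Nowak \cite{KKN21} for larger $n$. The estimates of \cite{KKN21} give the two-sided chain a gap of order $1/n$, so its lazy version mixes on each connected component in time
\begin{equation}\label{eq:T}
O(n^2\log|G|).
\end{equation}
To our knowledge this is the best bound available for general groups. For $n=\Theta(\log|G|)$ it is $O(\log^3|G|)$, which is weaker than \eqref{eq:dixon}.

Better bounds are known for special families. For $G=\mathbb{F}_2^k$, Pillai and Smith \cite{PS26} recently proved
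\begin{equation}\label{eq:PS}
\tmix=O(nk\log n),
\end{equation}
and they also analysed a related walk for Heisenberg groups. The square case $G=\mathbb{F}_p^n$, which lies outside our range of parameters, is studied in \cite{BH25,BO26}.

\subsection{The connection with Kac's walk}
Kac's walk on the sphere also evolves by combining two random coordinates at each step. Jain, Pillai, Sah, Sawhney, and Smith \cite{JPSSS20} observed that it does dimension reduction long before it mixes on the rotation group. They control only small marginals, deduce that a short stretch of the walk has a property that holds uniformly over all sparse vectors, and finish with fresh randomness. For their discrete variant, in which $(x_i,x_j)$ becomes $(x_i\pm x_j)/\sqrt2$, they have no coupling to use. They write down a one-step recursion for the moments of a coordinate, and close it with a correlation inequality that lets them treat the two interacting coordinates as independent \cite[Section~4]{JPSSS20}.

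Product replacement is a group-valued analogue of that process, and our proof has a similar outline. Our recursion is for the entropy of marginals. The role of the correlation inequality is played by submodularity.

\subsection{Main Results}
Logarithms are natural, and all groups are nontrivial.

\begin{theorem}\label{thm:main}
There are absolute constants $C_0,C_1$ such that for every finite group $G$, every $n\ge C_0\log|G|$, and every $\epsilon\in(0,1/4]$, the product replacement chain satisfies
\[
\tmix(\epsilon)\le C_1\,n\log(n|G|)\log(1/\epsilon).
\]
The same holds for the two-sided chain.
\end{theorem}

\begin{remark}
The group $\mathbb{F}_2^k$ has no generating tuple of length less than $\log_2|G|$. Among hypotheses involving only $|G|$, ours is therefore optimal up to the value of $C_0$. In this range the theorem improves \eqref{eq:T} by a factor of order at least $n/\log n$, and by a factor of order $n$ once $|G|\ge n$. It improves \eqref{eq:PS} to $O(n(k+\log n))$.
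\end{remark}

\begin{corollary}\label{cor:alg}
Given $r$ generators of $G$ and $n\ge\max(r,C_0\log|G|)$, pad the generators with identities to form an $n$-tuple. For $\epsilon\in(0,1/4]$, after $O(n\log(n|G|)\log(1/\epsilon))$ steps the tuple is within $\epsilon+e^{-n/2}$ in total variation of $n$ independent uniform elements of $G$. If $r=O(\log|G|)$, $n=\Theta(\log|G|)$, and $\epsilon$ is fixed, this takes $O(\log^2|G|)$ group operations.
\end{corollary}

The matching lower bound is elementary.

\begin{theorem}\label{thm:lower}
Let $n\ge C_0\log|G|$. If $G$ is cyclic, then $\tmix\ge n\log(n|G|/32)$. For every $G$,
\[
\tmix=\Omega\Big(n\log n+\frac{n\log|G|}{\log n}\Big).
\]
\end{theorem}

Thus, for every $q\ge2$ and $n\ge C_0\log q$, the largest mixing time among groups of order $q$ is $\Theta(n\log(nq))$.

\subsection{Techniques}
The proof has two phases. The first lowers the density of $X_t$, outside an event of small probability, from $|G|^n$ to $e^{n/200}$. The second turns this rough bound into mixing.

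In the first phase we follow the entropy of a random set of coordinates. Because $n\ge C_0\log|G|$, two further coordinates are nearly independent given this set. The telescoping argument that shows this is known as pinning or correlation rounding \cite{Mon08,RT12}, and hierarchies of marginal entropies also appear in work on propagation of chaos \cite{Lac23}. Multiplying two nearly independent entries gains a constant amount of entropy unless their law is close to uniform on a subgroup. This dichotomy goes back to Fournier \cite{Fou77}, and a related one drives the algorithms of \cite{Coo02,Dix08}. After excluding proper subgroups, we find that the entries usually generate an expander. A pointwise form of the same recursion then bounds the density of the entire tuple. Its point is that a product is unpredictable as soon as one of its factors is.

For expanding tuples, updating a coordinate is comparable to resampling it; comparisons on a good part of the state space are also used in \cite{Pak00,PS26}. This gives a constant rate of decay for functions of high degree, but only rate $1/n$ for functions of low degree. In the second phase we remove the latter using a uniform property of a typical stretch of $O(n\log n)$ moves: no small set of coordinates stays small, whatever cancellations take place. This is our counterpart of the restricted isometry property in \cite{JPSSS20}. It is also what excludes proper subgroups in the first phase.

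We do not use property (T). The only deep input is a bound on the number of maximal subgroups.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and the facts about the growth of small sets. Section~\ref{sec:entropy} contains the first phase, and Section~\ref{sec:main} contains the second phase and the proof of Theorem~\ref{thm:main}. The lower bounds are in Section~\ref{sec:lower}, and some questions are in Section~\ref{sec:open}. Two elementary lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}
Write $\ell=\log|G|\ge\log2$. We always assume $n\ge C_0\ell$ with $C_0$ sufficiently large, so $n$ is large as well. The constants in $O(\cdot)$ and $\lesssim$ are absolute and do not depend on $C_0$. We work with the one-sided chain until the end of Section~\ref{sec:main}.

Let $u$ be the uniform measure on $G$. Densities, integrals, and norms are taken with respect to $u$ or $u^n$, and $\|\cdot\|$ is the $L^2$ norm or the associated operator norm. We identify a law with its density, so $\TV(p,q)=\int(p-q)^+$. Shannon entropy and mutual information are denoted by $\Ent$ and $\Inf$. We write $\avg$ for a uniform average, $S+j$ for $S\cup\{j\}$, $x_S$ for $(x_i)_{i\in S}$, and $x_{-i}$ for $x_{[n]\setminus\{i\}}$.

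\subsection{Robust and expanding tuples}
We use the following two results. The first depends on the classification of finite simple groups.

\begin{theorem}[Liebeck, Pyber, and Shalev \cite{LPS07}]\label{thm:LPS}
Every finite group $G$ has $O(|G|^{3/2})$ maximal subgroups.
\end{theorem}

\begin{theorem}[{Matrix Hoeffding inequality, \cite[Theorem~1.3]{Tro12}}]\label{thm:tropp}
Let $B_1,\dots,B_k$ be independent self-adjoint $N\times N$ matrices with mean zero and norm at most $1$. Then $\Prob[\|\sum_jB_j\|\ge z]\le2Ne^{-z^2/(8k)}$ for all $z\ge0$.
\end{theorem}

A union bound over maximal subgroups gives
\begin{equation}\label{eq:pi-u}
\TV(\pi,u^n)=u^n(G^n\setminus\Gamma)\le O(|G|^{3/2})2^{-n}\le e^{-n/2}.
\end{equation}

For a tuple $y$ of any length, define an operator on $L^2(G)$ by $A_y\varphi(g)=\avg_{j,s}\varphi(gy_j^s)$. Let $\lambda(y)$ be its norm on the functions of mean zero. Theorem~\ref{thm:tropp} gives the usual quantitative form of the Alon--Roichman theorem \cite{AR94}:
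\begin{equation}\label{eq:AR}
u^k\{y\in G^k:\lambda(y)>1/2\}\le2|G|e^{-k/32}.
\end{equation}

\begin{definition}
A tuple $x\in G^n$ is \emph{robust} if every proper subgroup omits more than $n/20$ of its entries. It is \emph{expanding} if $\lambda(x)\le19/20$. Let $\mc B\subseteq G^n$ be the set of tuples that are not expanding.
\end{definition}

By \eqref{eq:AR}, $u^n(\mc B)\le e^{-n/40}$. Also $\lambda(x_{-i})\le(n\lambda(x)+1)/(n-1)$, so
\begin{equation}\label{eq:fiber}
\lambda(x_{-i})>24/25\quad\text{implies}\quad x\in\mc B,\text{ whatever the value of }x_i.
\end{equation}
If instead $\lambda(x_{-i})\le24/25$, then every $\varphi\in L^2(G)$ satisfies
\begin{equation}\label{eq:fiber-gap}
\|A_{x_{-i}}\varphi\|^2\le\|\varphi\|^2-\tfrac1{25}\operatorname{Var}_u(\varphi).
\end{equation}

\subsection{Growth of small sets}
The following definition describes a set that must spread along a move, but may shrink whenever the move lies inside it.

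\begin{definition}
Let $(a_t,b_t)$, $t=1,2,\dots$, be ordered pairs of distinct indices. A sequence $S_0,S_1,\dots$ of subsets of $[n]$ is a \emph{track} for these pairs if, for every $t\ge1$:
\begin{enumerate}
\item $S_{t-1}$ and $S_t$ agree outside $\{b_t\}$;
\item if $a_t\notin S_{t-1}$, then $S_t=S_{t-1}$;
\item if $a_t\in S_{t-1}$, then $b_t\in S_{t-1}\cup S_t$.
\end{enumerate}
A track is \emph{small} if $1\le|S_t|\le n/10$ for all $t$.
\end{definition}

A track that starts from a nonempty set never becomes empty. Throughout the paper,
\[
L=\lceil100\,n\log n\rceil.
\]

\begin{lemma}\label{lem:track}
For independent uniformly random pairs, the probability that there is a small track $S_0,\dots,S_L$ is at most $1/n$.
\end{lemma}

The proof is in Appendix~\ref{app:track}. We also need to know that a large set is unlikely to become small again. Put
\[
p_k^+=\frac{k(n-k)}{n(n-1)},\qquad p_k^-=\frac{k(k-1)}{n(n-1)}.
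\]
Then
\begin{equation}\label{eq:rates}
\tfrac12p_k^+-2p_k^-\ge\frac k{4n}\qquad\text{for }1\le k\le n/10.
\end{equation}
Let $n_0=\lfloor n/10\rfloor$ and $\omega(k)=2^{-\min(k,n_0)}$, and define
\[
\widetilde\omega(k)=\omega(k)-p_k^+\big(\omega(k)-\omega(k+1)\big)+p_k^-\big(\omega(k-1)-\omega(k)\big).
\]
Using \eqref{eq:rates} for $k<n_0$, and $\widetilde\omega(k)\le\omega(k-1)$ for $k\ge n_0$, we get
\begin{equation}\label{eq:drift}
\widetilde\omega(k)\le\Big(1-\frac1{4n}\Big)\omega(k)+2^{1-n_0}\qquad\text{for }1\le k\le n.
\end{equation}
Suppose that $y_0\le2^{-n_0}$ and $y_{t+1}\le(1-\frac1{4n})y_t+2^{1-n_0}$. Induction gives $y_t\le8n2^{-n_0}$, and hence
\begin{equation}\label{eq:iterate}
2^{n/20}y_t\le e^{-n/30}\qquad\text{for all }t\ge0.
\end{equation}

Our first application counts the entries outside a subgroup, a statistic also used in \cite{BP18,PTZ20}.

\begin{lemma}\label{lem:robust}
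For every $X_0\in\Gamma$ and every $t\ge L$, the tuple $X_t$ is robust with probability at least $1-2/n$.
\end{lemma}

\begin{proof}
Fix a maximal subgroup $K$, and let $S_t$ be the set of positions where $X_t$ has an entry outside $K$. Then $S_0\ne\emptyset$. A move whose source is outside $S_t$ does not change this set. A move with source in $S_t$ and target outside it adds the target. So $(S_t)$ is a track for the pairs (source, target). Let $\sigma_K$ be the first time that $|S_t|>n/10$. By Lemma~\ref{lem:track}, with probability at least $1-1/n$ we have $\sigma_K\le L$ for all $K$ at once.

Given the past, a set of size $k$ grows by one with probability $p_k^+$ and shrinks by one with probability at most $p_k^-$. Since $\omega$ is nonincreasing, the conditional expectation of $\omega(|S_{t+1}|)$ is at most $\widetilde\omega(|S_t|)$. Apply \eqref{eq:drift} and \eqref{eq:iterate} from time $\sigma_K$ onwards. Markov's inequality gives
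\[
\Prob[\sigma_K\le L,\ |S_t|\le n/20]\le e^{-n/30}\qquad(t\ge L).
\]
By Theorem~\ref{thm:LPS}, the sum of these bounds over $K$ is at most $1/n$.
\end{proof}

\subsection{Almost invariant measures}
For a probability measure $\mu$ on $G$, let $\mu g$ be its image under right multiplication by $g$, and put
\[
\kappa(\mu)=\sum_{g\in G}\mu(\{g\})\TV(\mu g,\mu).
\]

\begin{lemma}\label{lem:stabilizer}
If $\kappa(\mu)\le10^{-4}$, then either $\TV(\mu,u)\le2\sqrt{\kappa(\mu)}$, or some proper subgroup $K$ has $\mu(K)\ge0.99$.
\end{lemma}

Statements of this kind are well known (compare \cite{Fou77}). A short proof is in Appendix~\ref{app:stabilizer}.

\section{Density Bounds from the Entropy of Marginals}\label{sec:entropy}
The goal of this section is the following.

\begin{proposition}\label{prop:phase1}
For every $X_0\in\Gamma$ there are a time $t=O(n\log(n|G|))$ and a function $f$ on $G^n$, pointwise at most the density of $X_t$, such that
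\[
0\le f\le e^{n/200}\qquad\text{and}\qquad\int f\ge0.98.
\]
\end{proposition}

\subsection{The one-step recursion}
Let $X$ be any random element of $G^n$. We write $X_i$ and $X_S$ for its entries and marginals; the subscript $t$ is reserved for time. Define
\[
D(m)=m\ell-\avg_{|S|=m}\Ent(X_S).
\]
The first and second differences of $D$ are
\begin{align*}
d(m)&=D(m+1)-D(m)=\avg_{S,i}\big[\ell-\Ent(X_i\mid X_S)\big],\\
I(m)&=d(m+1)-d(m)=\avg_{S,i,j}\Inf(X_i;X_j\mid X_S).
\end{align*}
Here $S$ ranges over the sets of size $m$, and $i,j$ over distinct indices outside $S$. Since $0\le d(m)\le\ell$, we have $0\le D(m)\le D(n)\le n\ell$. Moreover
\begin{equation}\label{eq:pin}
I(m)\ge0\qquad\text{and}\qquad\sum_{m=0}^{n-2}I(m)\le\ell.
\end{equation}
This inequality will close the recursion. A subscript $t$ on any of these quantities means that it is computed for $X=X_t$.

The probability that a move has its target inside a given set of size $m+1$ and its source outside is
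\[
\alpha_m=\frac{(m+1)(n-m-1)}{n(n-1)}.
\]

\begin{lemma}\label{lem:step}
Let $X'$ be obtained from $X$ by one step, and let $D'$ be the function $D$ for $X'$. For $0\le m\le n-2$,
\begin{equation}\label{eq:step-a}
D(m+1)-D'(m+1)\ge\alpha_m\avg_{S,i,j,s}\big[\Ent(X_iX_j^s\mid X_S)-\Ent(X_i\mid X_S)\big].
\end{equation}
Given $S$ and $i$, let $Y$ be the identity with probability $1/2$, and otherwise let $Y=X_j^s$ with $j\notin S+i$ and $s$ uniformly random. These choices are independent of $X$. If $m+1\le n/2$, then also
\begin{equation}\label{eq:step-b}
D(m+1)-D'(m+1)\ge2\alpha_m\avg_{S,i}\big[\Ent(X_iY\mid X_S)-\Ent(X_i\mid X_S)\big].
\end{equation}
\end{lemma}

\begin{proof}
Fix a set $W$ of size $m+1$. The law of $X'_W$ is a mixture over the moves. A move with target outside $W$ leaves $X_W$ unchanged. A move with both indices in $W$ applies a bijection to $X_W$, and so preserves its entropy. A move with target $i\in W$ and source $j\notin W$ changes the entropy by the bracket in \eqref{eq:step-a}, with $S=W\setminus\{i\}$. Concavity of entropy and averaging over $W$ give \eqref{eq:step-a}.

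For \eqref{eq:step-b}, group the mixture differently before using concavity. For each $i\in W$, combine all moves with target $i$ and source outside $W$ with an equal mass of moves whose target is outside $W$. There is enough of the latter, since $\alpha_m\le1/2\le1-(m+1)/n$. The combined component has weight $2\alpha_m/(m+1)$ and has the law of $(X_S,X_iY)$.
\end{proof}

\subsection{Expansion at most times}

\begin{proposition}\label{prop:expand}
For every $X_0\in\Gamma$, $t_0\ge L$, and $T\ge1$,
\[
\avg_{t_0\le t<t_0+T}\Prob[X_t\in\mc B]\lesssim\eta^{1/4},\qquad\text{where }\eta=\frac{n\ell}T+\frac\ell n.
\]
\end{proposition}

\begin{proof}
We may assume $\eta\le1$. Note that $1/n\lesssim\eta$. Let $\mc M$ be the set of integers in $[n/4,n/2-1]$. Then $|\mc M|\ge n/5$, and $\alpha_m\ge1/8$ for $m\in\mc M$. Choose $t\in[t_0,t_0+T)$, $m\in\mc M$, a set $S$ of size $m$, and $i\notin S$, each uniformly and independently of the chain. Write $X=X_t$. Information quantities are computed for fixed $t,S,i$, and $\E$ includes the average over these choices.

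\emph{Step 1: two mutual informations are small.} Since $\Ent(X_iY\mid Y,X_S)=\Ent(X_i\mid Y,X_S)$, the bracket in \eqref{eq:step-b} equals
\[
\Inf(Y;X_iY\mid X_S)-\Inf(Y;X_i\mid X_S).
\]
Revealing the random choices in $Y$ shows that the second term is at most $\avg_j\Inf(X_j;X_i\mid X_S)$. By \eqref{eq:pin}, its mean is at most $5\ell/n$. Summing \eqref{eq:step-b} over $t$ shows that the mean of the bracket is at most $4n\ell/T$. Therefore
\begin{equation}\label{eq:two-infs}
\E\big[\Inf(Y;X_iY\mid X_S)+\Inf(Y;X_i\mid X_S)\big]\lesssim\eta.
\end{equation}

\emph{Step 2: the conditional law of a new entry is almost invariant.} Condition on $t$, $S$, and the value of $X_S$. For $i\notin S$, let $\mu_i,\nu_i,q_i$ be the conditional laws of $X_i$, $Y$, and $X_iY$. Put $\mu=\avg_{i\notin S}\mu_i$. Let $e_i$ be the sum of the square roots of $\Inf(Y;X_i)$ and $\Inf(Y;X_iY)$ under this conditioning.

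Pinsker's inequality compares the law of $(X_i,Y)$ with $\mu_i\otimes\nu_i$, and the law of $(X_iY,Y)$ with $q_i\otimes\nu_i$. Apply the bijection $(a,y)\mapsto(ay,y)$ to the first comparison and use the triangle inequality. This gives
\[
\sum_y\nu_i(\{y\})\TV(\mu_iy,q_i)\le e_i.
\]
The identity has $\nu_i$-mass at least $1/2$, so $\TV(\mu_i,q_i)\le2e_i$. Hence
\[
\sum_y\nu_i(\{y\})\TV(\mu_iy,\mu_i)\le3e_i.
\]
As measures, $\nu_i\ge\frac14\avg_{j\notin S+i}\mu_j$, and so $\mu\le4\nu_i+\frac2n\mu_i$. By convexity of total variation,
\[
\kappa(\mu)\le\avg_{i\notin S}\sum_y\mu(\{y\})\TV(\mu_iy,\mu_i)\le12\avg_{i\notin S}e_i+\frac2n.
\]
Now \eqref{eq:two-infs} and Jensen's inequality give $\E\kappa(\mu)\lesssim\eta^{1/2}$.

\emph{Step 3: it is almost uniform.} Let $\mc E$ be the event that every proper subgroup omits more than $n/50$ of the entries $X_i$ with $i\notin S$. Suppose that $X$ is robust, and fix a maximal subgroup. Over the choice of $S$, the number of omitted entries outside $S$ is hypergeometric with mean at least $n/40$. By Hoeffding's inequality, it is at most $n/50$ with probability at most $e^{-n/20000}$. Theorem~\ref{thm:LPS} and Lemma~\ref{lem:robust} now give $\Prob[\mc E^c]\le3/n$.

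Suppose that $(t,S,X_S)$ is such that $\mu(K)\ge0.99$ for some proper subgroup $K$. The conditional expected number of $i\notin S$ with $X_i\notin K$ is then at most $n/100$, so $\mc E$ fails with conditional probability at least $1/2$. Such a $K$ therefore exists with probability at most $6/n$. By Lemma~\ref{lem:stabilizer},
\begin{equation}\label{eq:near-uniform}
\E\TV(\mu,u)\le2\,\E\sqrt{\kappa(\mu)}+10^4\,\E\kappa(\mu)+\frac6n\lesssim\eta^{1/4}.
\end{equation}

\emph{Step 4: comparison with independent elements.} Fix $t$, and reveal the entries of $X$ in a uniformly random order. Given the first $m$ positions and their entries, the next entry $Z_m$ has the law $\mu$ of Step 2, where $S$ is the set of revealed positions. For each $m\in\mc M$ in turn, use a maximal coupling with fresh randomness to couple $Z_m$ to an element $\widehat Z_m$ that is uniform given the past. Then $\widehat Z=(\widehat Z_m)_{m\in\mc M}$ has independent uniform entries. Averaged over $t$, the expected fraction of $m\in\mc M$ with $Z_m\ne\widehat Z_m$ is the left side of \eqref{eq:near-uniform}.

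If this fraction is at most $1/8$ and $\lambda(\widehat Z)\le1/2$, then $\lambda((Z_m)_{m\in\mc M})\le3/4$. In that case $\lambda(X)\le1-|\mc M|/(4n)\le19/20$. By \eqref{eq:AR} and Markov's inequality,
\[
\avg_t\Prob[X_t\in\mc B]\le2|G|e^{-n/160}+8\,\E\TV(\mu,u)\lesssim\eta^{1/4}.\qedhere
\]
\end{proof}

\subsection{A pointwise form of the recursion}
Let $X$ again be an arbitrary random tuple. For $i\notin S$, let $p_{i|S}$ be the conditional density of $X_i$ given $X_S$, and put
\[
w_{i|S}=\log p_{i|S}(X_i)\le\ell.
\]
Thus $d(m)=\avg_{S,i}\E w_{i|S}$. Write $p_i^*=p_{i|[n]\setminus\{i\}}$, and define
\[
\tau_i=\E\TV(p_i^*,u),\qquad\tau=\avg_i\tau_i.
\]
The next lemma says that entropy is produced at a constant rate unless a typical entry is nearly uniform given \emph{all} the others.

\begin{lemma}\label{lem:production}
In the notation of Lemma~\ref{lem:step}, $D'(n)\le D(n)$ and
\[
\tau\le\Prob[X\in\mc B]+5\sqrt{D(n)-D'(n)}.
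\]
\end{lemma}

\begin{proof}
Condition on the target $i$ and on $X_{-i}$. Write $p=p_i^*$ and $A=A_{X_{-i}}$. The step replaces $p$ by the average $Ap$ of its translates $p_{j,s}$. The resulting gain in entropy is the average relative entropy of $p_{j,s}$ with respect to $Ap$. Relative entropy dominates squared Hellinger distance, and the mean minimizes mean squared distance. So the gain is at least
\[
\avg_{j,s}\big\|\sqrt{p_{j,s}}-\sqrt{Ap}\big\|^2\ge\avg_{j,s}\big\|\sqrt{p_{j,s}}-A\sqrt p\big\|^2=1-\|A\sqrt p\|^2\ge0.
\]
If $\lambda(X_{-i})\le24/25$, then by \eqref{eq:fiber-gap} this is at least
\[
\frac1{25}\Big(1-\Big(\int\sqrt p\Big)^2\Big)\ge\frac1{25}\TV(p,u)^2.
\]
By \eqref{eq:fiber}, the other case has probability at most $\Prob[X\in\mc B]$. By concavity, $D(n)-D'(n)$ is at least the expected gain, averaged over $i$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

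Let $F_j$ be the event that $p_j^*(X_j)>2$, and let $\mc A$ be the event that at most $n/8$ of the $F_j$ occur. We record three estimates:
\begin{equation}\label{eq:basic}
\Prob[\mc A^c]\le16\tau,\qquad\E w_{i|S}^-\le\tau_i,\qquad\E(w_{i|S}-w_{i|S'})^+\le2\tau_i\quad(S\subseteq S',\ i\notin S').
\end{equation}
The first holds because $p\one_{p>2}\le2(p-1)^+$, so that $\Prob[F_j]\le2\tau_j$. For the others, note that $\E\TV(p_{i|S},u)\le\tau_i$ by convexity. Both then follow from the inequality
\begin{equation}\label{eq:log-tv}
\int p\log^+(q/p)\le\int(q-p)^+=\TV(p,q),
\end{equation}
valid for any two densities.

For $0\le k\le n-1$, define
\[
v(k)=\avg_{|S|=k,\ i\notin S}\E\big[\one_{\mc A}\,w_{i|S}^+\big].
\]
A lower bound on the entropy gain in terms of total variation can never exceed a constant. The following bound can be as large as a constant times $\ell$.

\begin{lemma}\label{lem:pointwise}
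For $n/4\le k\le n-1$,
\[
D(k)-D'(k)\ge\alpha_{k-1}\Big(\tfrac12v(k)-I(k-1)-5\tau\Big).
\]
\end{lemma}

\begin{proof}
Put $m=k-1$, and fix $S,i,j,s$ as in \eqref{eq:step-a}. Let $Z=X_iX_j^s$, and let $q$ be its conditional density given $X_S$. Then $\ell-\Ent(Z\mid X_S)=\E\log q(Z)$. Given $X_{-j}$, the element $Z$ is a bijective function of $X_j$. By convexity, $\E\TV(q,u)\le\tau_j$.

We bound $\log q(Z)$ separately off and on $F_j$. Condition on $X_{-j}$ and integrate over $X_j$, whose density is at most $2$ off $F_j$. This gives
\[
\E\big[\one_{F_j^c}\log q(Z)\big]\le\E\big[\one_{F_j^c}(q(Z)-1)^+\big]\le2\,\E\int(q-1)^+\le2\tau_j.
\]
On $F_j$ we use
\[
\log q(Z)\le w_{i|S+j}+\log^+\frac{q(X_iX_j^s)}{p_{i|S+j}(X_i)}.
\]
Condition on $X_{S+j}$, and apply \eqref{eq:log-tv} to $p_{i|S+j}$ and the translate $a\mapsto q(aX_j^s)$. The expectation of the last term is at most $\tau_i+\tau_j$. Altogether,
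\[
\E\log q(Z)\le\E\big[\one_{F_j}w_{i|S+j}\big]+\tau_i+3\tau_j.
\]

The average in \eqref{eq:step-a} equals $d(m)-\avg\E\log q(Z)$, and $d(m)=\avg\E w_{i|S+j}-I(m)$. So this average is at least
\[
\avg\E\big[\one_{F_j^c}w_{i|S+j}\big]-I(m)-4\tau\ \ge\ \avg\E\big[\one_{F_j^c}w^+_{i|S+j}\big]-I(m)-5\tau,
\]
where we used \eqref{eq:basic}. Given $i$ and the set $S'=S+j$, the index $j$ is uniform in $S'$. Since $|S'|\ge n/4$, on $\mc A$ the event $F_j^c$ holds for at least half of the $j\in S'$. The last average is therefore at least $v(k)/2$.
\end{proof}

\begin{proposition}\label{prop:density}
Start the chain from any law on $G^n$ with $D_0(n)\le\Delta$, and let $f_t$ be the density of $X_t$. Let $T\ge1$, $1/n\le\beta\le1/4$, and $\gamma>0$, and put
\[
\theta=\avg_{0\le t<T}\Prob[X_t\in\mc B]+5\sqrt{\Delta/T}.
\]
Then there is a time $t<T$ with
\[
\Prob\big[f_t(X_t)>e^{\gamma n}\big]\lesssim\theta+\frac1\gamma\Big(\theta+\frac{\Delta\log(1/\beta)}T+\beta\ell\Big).
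\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:production}, Jensen's inequality, and telescoping give $\avg_t\tau(X_t)\le\theta$. Let $\mc K$ be the set of integers in $[n/4,(1-\beta)n]$. Summing Lemma~\ref{lem:pointwise} over $t$ gives
\[
\avg_tv_t(k)\le\frac{2\Delta}{T\alpha_{k-1}}+2\avg_tI_t(k-1)+10\theta\qquad(k\in\mc K).
\]
Since $\alpha_{k-1}\ge(n-k)/(4n)$, we have $\sum_{k\in\mc K}1/\alpha_{k-1}\lesssim n\log(1/\beta)$. Together with \eqref{eq:pin}, this yields
\[
\avg_t\sum_{k\in\mc K}v_t(k)\lesssim\frac{n\Delta\log(1/\beta)}T+\ell+n\theta.
\]

For $k<n/4$, the last estimate in \eqref{eq:basic} gives $v(k)\le v(k+\lceil n/4\rceil)+2\tau$, and $k+\lceil n/4\rceil\in\mc K$. There are at most $\beta n$ values $k>(1-\beta)n$, and each has $v(k)\le\ell$. Finally, the chain rule, averaged over all orderings of the coordinates, gives the pointwise identity
\[
\log f_t(X_t)=\sum_{k=0}^{n-1}\ \avg_{|S|=k,\ i\notin S}w_{i|S}.
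\]
Combining these facts, and using $\ell\le\beta n\ell$, we obtain
\[
\avg_t\E\big[\one_{\mc A_t}\log^+f_t(X_t)\big]\le\avg_t\sum_{k=0}^{n-1}v_t(k)\lesssim n\Big(\theta+\frac{\Delta\log(1/\beta)}T+\beta\ell\Big).
\]
Since $\avg_t\Prob[\mc A_t^c]\le16\theta$, Markov's inequality proves the claimed bound on average over $t$.
\end{proof}

We apply this proposition twice.

\begin{proof}[Proof of Proposition~\ref{prop:phase1}]
Let $M$ be a large absolute constant, and take $C_0\ge M$. The implied constants below do not depend on $M$. Put
\[
T=\lceil Mn\ell\rceil,\qquad\beta=\frac1{M\ell}\in[1/n,1/4],\qquad\gamma_1=\log(M\ell)\ge1.
\]
By Proposition~\ref{prop:expand}, the average of $\Prob[X_t\in\mc B]$ over any $T$ consecutive times from $L$ onwards is $O(M^{-1/4})$.

First apply Proposition~\ref{prop:density} to the chain started from the law of $X_L$, with $\Delta=n\ell$ and $\gamma=\gamma_1$. Then $\theta\lesssim M^{-1/4}$, $\Delta\log(1/\beta)/T\le\gamma_1/M$, and $\beta\ell=1/M$. So there is $t_1\in[L,L+T)$ for which the event
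\[
\mc E_1=\{f_{t_1}(X_{t_1})\le e^{\gamma_1n}\}
\]
has probability $1-O(M^{-1/4})\ge0.99$.

Now start the chain from the law of $X_{t_1}$ conditioned on $\mc E_1$. This law has density at most $2e^{\gamma_1n}$, so we may take $\Delta=2\gamma_1n$. The conditioning at most doubles the probability of being in $\mc B$ at any later time. Also
\[
\frac\Delta T\le\frac{\Delta\log(1/\beta)}T\le\frac{2\log^2(M\ell)}{M\ell}\lesssim M^{-1/2},
\]
so again $\theta\lesssim M^{-1/4}$. Apply Proposition~\ref{prop:density} with $\gamma=1/200$. We get a time $t\in[t_1,t_1+T)$ at which the conditional density $h$ of $X_t$ satisfies
\[
\int h\one_{h\le e^{n/200}}\ge1-O(M^{-1/4})\ge0.99.
\]
Take $f=\Prob[\mc E_1]\,h\one_{h\le e^{n/200}}$, and note that $t<L+2T=O(n\log(n|G|))$.
\end{proof}

\section{Optimal Mixing for Arbitrary Groups: Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:alg}}\label{sec:main}

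\subsection{Growth of the degree}
Let $E_k$ be the operator on $L^2(G^n)$ that averages over the $k$th coordinate. For $S\subseteq[n]$, put
\[
\Pi_S=\prod_{k\in S}(1-E_k)\prod_{k\notin S}E_k.
\]
These are the orthogonal projections of the Efron--Stein decomposition \cite{ES81}, and they sum to the identity. Let $V_S$ be the range of $\Pi_S$. A move $R$ is a bijection of $G^n$, and it acts on densities by the unitary operator $U\varphi=\varphi\circ R^{-1}$. One step of the chain acts by $P=\E U$.

\begin{lemma}\label{lem:degree}
If the move has target $i$ and source $j$, then $\Pi_{S'}U\Pi_S=0$ unless $S,S'$ is a track for the pair $(i,j)$. Moreover, for a random move and every $\varphi$ of mean zero,
\begin{equation}\label{eq:degree}
\E\sum_{S\ne\emptyset}\omega(|S|)\|\Pi_SU\varphi\|^2\le\sum_{S\ne\emptyset}\widetilde\omega(|S|)\|\Pi_S\varphi\|^2.
\end{equation}
\end{lemma}

\begin{proof}
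The operator $U$ commutes with $E_k$ for $k\notin\{i,j\}$, and $UE_i=E_iU=E_i$. So it preserves $V_W\oplus V_{W+j}$ for each $W\subseteq[n]\setminus\{j\}$, and it is the identity there if $i\notin W$.

Suppose that $i\in W$. A function in $V_W$ does not depend on $x_j$ and has mean zero in $x_i$. After substituting $x_ix_j^{-s}$ for $x_i$, it has mean zero in $x_j$. Thus $\Pi_WU\Pi_W=0$, which completes the proof of the first claim.

It also follows that $\|\Pi_WU\varphi\|=\|\Pi_WU\Pi_{W+j}\varphi\|\le\|\Pi_{W+j}\varphi\|$. The norm of the component in $V_W\oplus V_{W+j}$ is preserved, and $\omega$ is nonincreasing. So the contribution of this component to the weighted sum increases by at most
\[
\big(\omega(|W|)-\omega(|W|+1)\big)\big(\|\Pi_{W+j}\varphi\|^2-\|\Pi_W\varphi\|^2\big).
\]
Sum over all $W$ with $i\in W$ and $j\notin W$, and average over the move. A set of size $k$ occurs as $W$ with probability $p_k^+$, and as $W+j$ with probability $p_k^-$. This gives \eqref{eq:degree}.
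\end{proof}

\subsection{From a density bound to mixing}

\begin{proposition}\label{prop:phase2}
Suppose that $0\le f\le e^{n/200}$ and $c=\int f\le1$. Then $P^{2L}f\ge c(1-1/n)+g$ pointwise, for some function $g$ with $\|g\|\le1/n$.
\end{proposition}

\begin{proof}
Let $U_1,U_2,\dots$ be the operators of the successive moves. Let $\mc G$ be the event that the first $L$ pairs (target, source) have no small track. By Lemma~\ref{lem:track}, $\Prob[\mc G]\ge1-1/n$. Put $\varphi=f-c$, and for $t\ge L$ define
\[
g_t=\E\big[\one_{\mc G}\,U_t\cdots U_1\varphi\big].
\]
Then $g_{t+1}=Pg_t$ and $\|g_t\|_\infty\le\|\varphi\|_\infty\le e^{n/200}$. Since $f\ge0$,
\[
P^tf\ge\E\big[\one_{\mc G}\,U_t\cdots U_1f\big]=c\,\Prob[\mc G]+g_t.
\]
It remains to prove that $\|g_{2L}\|\le1/n$.

We first bound the part of $g_t$ of low degree. Let $\Pi_>$, $\Pi_\le$, and $\Pi_{\mathrm{low}}$ be the sums of $\Pi_S$ over $|S|>n/10$, over $1\le|S|\le n/10$, and over $|S|\le n/20$, respectively. On $\mc G$, Lemma~\ref{lem:degree} gives
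\[
\Pi_\le U_L\Pi_\le\cdots\Pi_\le U_1\Pi_\le=0.
\]
Decompose according to the first time at which the degree exceeds $n/10$. That is, put $\varphi_0=\Pi_>\varphi$ and $\varphi_r=\Pi_>U_r\Pi_\le\cdots U_1\Pi_\le\varphi$ for $1\le r\le L$. Since all these functions have mean zero, on $\mc G$ we have
\[
U_t\cdots U_1\varphi=\sum_{r=0}^LU_t\cdots U_{r+1}\varphi_r\qquad(t\ge L).
\]

The function $\varphi_r$ depends only on the first $r$ moves and has norm at most $\|\varphi\|$. It has components only in spaces $V_S$ with $\omega(|S|)=2^{-n_0}$. Condition on the first $r$ moves, and apply \eqref{eq:degree}, \eqref{eq:drift}, and \eqref{eq:iterate} to the later ones. As $\omega(k)\ge2^{-n/20}$ for $k\le n/20$, we obtain
\[
\E\|\Pi_{\mathrm{low}}U_t\cdots U_{r+1}\varphi_r\|^2\le e^{-n/30}\|\varphi\|^2.
\]
This expectation is not conditioned on $\mc G$. We may use it because the indicator of $\mc G$ can be dropped after applying the triangle inequality. Hence
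\begin{equation}\label{eq:low}
\|\Pi_{\mathrm{low}}g_t\|^2\le(L+1)^2e^{-n/30}e^{n/100}\le e^{-n/100}.
\end{equation}
From the bound on $\|g_t\|_\infty$ we also have
\begin{equation}\label{eq:bad}
\|\one_{\mc B}g_t\|^2\le e^{n/100}u^n(\mc B)\le e^{-n/100}.
\end{equation}

Now write $P=\avg_iP_i$, where $P_i$ acts as $A_{x_{-i}}$ in the $i$th coordinate. Let $g$ be any function. On fibers with $\lambda(x_{-i})\le24/25$ we use \eqref{eq:fiber-gap}. On the other fibers $P_i$ is a contraction, and by \eqref{eq:fiber} they lie inside $\mc B$. Therefore
\[
\|P_ig\|^2\le\|g\|^2-\tfrac1{25}\big(\|(1-E_i)g\|^2-\|\one_{\mc B}g\|^2\big).
\]
Furthermore,
\[
\avg_i\|(1-E_i)g\|^2=\sum_S\frac{|S|}n\|\Pi_Sg\|^2\ge\tfrac1{20}\big(\|g\|^2-\|\Pi_{\mathrm{low}}g\|^2\big).
\]
Using $\|Pg\|^2\le\avg_i\|P_ig\|^2$ together with \eqref{eq:low} and \eqref{eq:bad}, we conclude that
\[
\|g_{t+1}\|^2\le\Big(1-\frac1{500}\Big)\|g_t\|^2+e^{-n/100}\qquad(t\ge L).
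\]
Thus $\|g_{2L}\|^2\le e^{-L/500}e^{n/100}+500e^{-n/100}\le n^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $X_0\in\Gamma$, and take $t$ and $f$ from Proposition~\ref{prop:phase1}. The density of $X_{t+2L}$ is at least $P^{2L}f$. By Proposition~\ref{prop:phase2}, its total variation distance from $u^n$ is at most
\[
\int(1-P^{2L}f)^+\le0.02+\frac2n.
\]
By \eqref{eq:pi-u}, its distance from $\pi$ is at most $1/4$. The distance from $\pi$ does not increase with time, so $\tmix=O(n\log(n|G|))$. The general case follows from $\tmix(\epsilon)\le\lceil\log_2(1/\epsilon)\rceil\tmix$; see \cite[Section~4.5]{LP17}.

It remains to treat the two-sided chain. Lemmas~\ref{lem:robust}, \ref{lem:pointwise}, and~\ref{lem:degree}, and inequality \eqref{eq:step-a}, were proved one move at a time. They use only two properties of a move. The new entry is a bijective function of either old entry when the other is fixed. And if one of the two old entries lies in a subgroup, the new entry lies in it exactly when the other does. Left multiplications have both properties.

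The side of multiplication matters in three places. In each, we apply the given argument to the right multiplications, which make up half of the moves.
\begin{itemize}
\item In \eqref{eq:step-b}, a left multiplication lowers the entropy by at most $\Inf(X_i;X_j\mid X_S)$, because $\Ent(X_j^sX_i\mid X_S)\ge\Ent(X_i\mid X_{S+j})$. So the inequality holds with its right side halved and $\alpha_mI(m)/2$ subtracted. By \eqref{eq:pin}, this still gives \eqref{eq:two-infs}.
\item In Lemma~\ref{lem:production}, left multiplications do not lower the entropy of the whole tuple. The lemma holds with $5\sqrt2$ in place of $5$.
\item At the end of the proof of Proposition~\ref{prop:phase2}, left multiplications do not increase the norm. The recursion holds with $1000$ in place of $500$.
\end{itemize}
These changes affect only absolute constants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
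Combine Theorem~\ref{thm:main} with \eqref{eq:pi-u}. Each step uses one multiplication and at most one inversion.
\end{proof}

\section{Matching Lower Bounds: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}
The arguments here are standard growth and counting estimates; compare \cite{PS26} for $G=\mathbb{F}_2^k$. They apply to both versions of the chain.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G=\mathbb{Z}/q\mathbb{Z}$, and start from $(1,0,\dots,0)$. Perform the same moves over $\mathbb{Z}$. A move raises the $\ell_1$ norm by at most the absolute value of the source entry. So the expected norm at time $t$ is at most $(1+1/n)^t\le e^{t/n}$.

Let $\mc E$ be the set of tuples with at least $n/4$ entries at cyclic distance at least $q/4$ from $0$. At least $\lfloor q/2\rfloor\ge q/3$ residues are at such a distance. By Hoeffding's inequality and \eqref{eq:pi-u}, $\pi(\mc E)\ge7/8$. On the other hand, Markov's inequality gives $\Prob[X_t\in\mc E]\le16e^{t/n}/(nq)$. This is at most $1/2$ for $t\le n\log(nq/32)$, which proves the first claim.

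For general $G$, fix a maximal subgroup $K$. It has a generating set of size at most $\log_2|K|<n$. Add one element outside $K$ and pad with identities, to get a tuple in $\Gamma$ with exactly one entry outside $K$. Since $p_k^+\le k/n$, the expected number of entries outside $K$ at time $t$ is at most $e^{t/n}$. Under $\pi$, this number is at least $n/4$ with probability at least $7/8$. As before, $\tmix\ge n\log(n/8)$.

Finally, $X_t$ takes at most $(2n^2)^t$ values. At time $\tmix$ it must take at least $\frac34|\Gamma|\ge\frac12|G|^n$ values. Hence $\tmix=\Omega(n\log|G|/\log n)$.
\end{proof}

\section{Open Problems}\label{sec:open}
Our argument needs $n\ge C_0\log|G|$, most importantly to make the correlations in \eqref{eq:pin} small. For shorter tuples it gives nothing, and it would be interesting to know whether $O(n\log(n|G|))$ holds on every connected component for all $n\ge5$. For bounded $n$ and the lazy two-sided chain, this follows from property (T). A second question is to find the order of $\tmix$ for an individual group, where our upper and lower bounds can differ by a factor of $\log n$. Finally, we do not know whether the cutoff proved in \cite{PTZ20} for fixed groups persists throughout the range of Theorem~\ref{thm:main}.

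\appendix

\section{Proof of Lemma~\ref{lem:track}}\label{app:track}
\begin{proof}
The conditions defining a track are symmetric in $S_{t-1}$ and $S_t$. So a track read backwards is a track for the reversed sequence of pairs.

Fix a starting time in $[0,L]$, a direction, and a set $S$ with $1\le|S|\le n/10$. Relabel time so that it starts at $0$ and increases in the chosen direction. For a small track with $S_0=S$, put
\[
J_t=\frac1{4n}\sum_{r<t}|S_r|.
\]
Let $\Phi_t$ be the sum of $e^{J_t}2^{-|S_t|}$ over all small tracks $S_0=S,S_1,\dots,S_t$.

Consider a track that ends in a set of size $k$. With probability $p_k^+$ it has a single extension, of size $k+1$. With probability $p_k^-$ it has two, of sizes $k$ and $k-1$. Otherwise it has a single extension, of size $k$. By \eqref{eq:rates}, the expected sum of $2^{-|S_{t+1}|}$ over its extensions is
\[
2^{-k}\big(1-\tfrac12p_k^++2p_k^-\big)\le2^{-k}e^{-k/(4n)}.
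\]
Thus $\Phi_t$ is a nonnegative supermartingale with $\Phi_0\le1$. The probability that it ever reaches $n^{5|S|}$ is at most $n^{-5|S|}$. The sum of these probabilities over all starting times, directions, and sets is at most
\[
2(L+1)\sum_{k\ge1}n^{-4k}\le\frac1n.
\]
Outside this event, every small track, read from any time in either direction, satisfies
\begin{equation}\label{eq:area}
J_t\le5|S_0|\log n+|S_t|\qquad\text{for all }t.
\end{equation}

Suppose that \eqref{eq:area} holds and that there is a small track on $[0,L]$. Read it from a time at which its size is least, in a direction with at least $L/2$ steps available. Then $J_t\ge t|S_0|/(4n)$. For $t\ge40n\log n$ this gives $J_t\ge10|S_0|\log n$, and so $|S_t|\ge J_t/2$ by \eqref{eq:area}. From then on,
\[
J_{t+1}\ge\Big(1+\frac1{8n}\Big)J_t.
\]
After a further $\lceil9n\log n\rceil$ steps we have $J_t\ge2n$, and hence $|S_t|\ge n$. Fewer than $L/2$ steps have been used, so this contradicts the smallness of the track.
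\end{proof}

\section{Proof of Lemma~\ref{lem:stabilizer}}\label{app:stabilizer}
\begin{proof}
Put $\delta(g)=\TV(\mu g,\mu)$ and $\rho=\sqrt{\kappa(\mu)}\le1/100$. Right translation preserves total variation, so $\delta(g^{-1})=\delta(g)$ and $\delta(gh)\le\delta(g)+\delta(h)$. By Markov's inequality, the set $W=\{g:\delta(g)\le\rho\}$ has $\mu(W)\ge1-\rho$.

Suppose that $\delta(g)\le1/2$. Then $\mu(Wg^{-1})=(\mu g)(W)\ge1/2-\rho>\rho$, so $Wg^{-1}$ meets $W$. Hence $g\in W^{-1}W$, and $\delta(g)\le2\rho$.

Since $4\rho\le1/2$, it follows that $K=\{g:\delta(g)\le2\rho\}$ is closed under multiplication. So $K$ is a subgroup. It contains $W$, and therefore $\mu(K)\ge0.99$. If $K$ is proper, we are done. If $K=G$, then $u=\avg_g\mu g$ and convexity give $\TV(\mu,u)\le\avg_g\delta(g)\le2\rho$.
\end{proof}

\end{document}
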